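# Diffusive scaling of the Eulerian walker in its critical state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Eulerian walker, or rotor walk, on $\mathbb Z^2$ in its stationary environment, a uniform spanning tree directed towards the walker. We prove that the mean square displacement after $n$ steps is of exact order $n$, as predicted in the physics literature in the 1990s, and we obtain stretched exponential tails on the scale $\sqrt n$. The rescaled paths are tight, and each limit point is a continuous space-filling curve parametrized by a multiple of area. The proof carries to the plane the method by which Kosygina, Marêché, Mountford and Peterson recover the path of a walk on $\mathbb Z$ from a joint Ray-Knight theorem.

## 1. Introduction

In 1996 Priezzhev, Dhar, Dhar and Krishnamurthy [PDDK96] proposed a deterministic self-interacting walk as a model of self-organized criticality. The walker rearranges its environment and drives it to a critical state with long-range correlations. Our aim is to determine how fast the walker moves in that state. We first describe the model, the known results and our approach.

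### 1.1. The Eulerian walker

Every vertex of $\mathbb Z^2$ carries a *rotor* pointing to one of its neighbors. At each step the rotor at the position $X_n$ of the walker turns clockwise to the next neighbor, and the walker follows it. Thus the step is determined by the initial rotor and the local time at the current site.

On a finite graph, the recurrent states are those in which the rotors away from the walker form a spanning tree directed towards it [PDDK96, HLMPPW08]. The *critical state* is the uniform law on these states. We work with its infinite volume limit:

- $X_0=0$;
- the rotors away from $0$ form the uniform spanning tree (UST) of $\mathbb Z^2$, directed towards $0$;
- the rotor at $0$ is uniform and independent of the tree.

Heuristics and simulations in [PDDK96, PPS98] predict the diffusion law
$$E|X_n|^2\asymp n. \tag{1.1}$$

The walker never repeats a directed edge, so $\max_{j\le n}|X_j|\ge c\sqrt n$. The difficulty is the upper bound, since some trees send the walker along a thin corridor at linear speed. Chan, Greco, Levine and Li [CGLL21] showed that the above environment is stationary as seen from the walker. They also proved an invariance principle for a class of walks with random rotor updates, which does not include the deterministic rule. Independent initial rotors pose a different problem, with predicted displacement $n^{1/3}$; see [FLP16]. To our knowledge, (1.1) has remained open.

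Our approach comes from Kosygina, Marêché, Mountford and Peterson [KMMP26], who build on [KP25]. They control a walk on $\mathbb Z$ through its local time profiles at a grid of stopping times. These profiles are ordered and Markovian, and time is the area under a profile. A long excursion between grid times forces many consecutive failures of neighboring profiles to merge. Its probability is therefore exponentially small, which outweighs the polynomial size of the grid.

For the Eulerian walker, suitable increments of the local time are indicators of nested planar regions, which we call cells. Each cell has an explicit law, and nested cells form a Markov chain. This is our joint Ray-Knight theorem (RKT). It rests on the cycle reversal property of planar rotor walks [PPS98, HLMPPW08, CCG15]. The main new work is to replace the merging assumption of [KMMP26]. We compare the walker with the contour of a spanning tree, and we bound the discrepancy by harmonic measure estimates that are uniform over all cells.

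### 1.2. Organization of the paper

Section 2 states the results. Section 3 proves the joint RKT, and Section 4 uses it to exclude long excursions between visits to a grid. The theorems are deduced in Section 5. Two technical lemmas are proved in the appendices.

## 2. Main results

Throughout, $(X_n)_{n\ge0}$ is the Eulerian walker on $\mathbb Z^2$ in its critical state.

**Theorem 2.1.** *There are $c,C>0$ such that for all $n\ge1$ and $\lambda>0$,*
$$P\Big(\max_{j\le n}|X_j|\ge\lambda\sqrt n\Big)\le C\exp(-c\lambda^{1/13}). \tag{2.1}$$
*For every $p>0$ there are $c_p,C_p>0$ such that $c_pn^{p/2}\le E|X_n|^p\le C_pn^{p/2}$ for all $n\ge1$. In particular, (1.1) holds.*

Extend $X$ to real times by linear interpolation and put
$$\mathcal X_n(t)=n^{-1/2}X_{nt},\qquad \mathcal L_n(t,x)=\#\{j<\lfloor nt\rfloor: X_j=\lfloor x\sqrt n\rfloor\},\qquad t\ge0,\ x\in\mathbb R^2.$$

**Theorem 2.2.** *The sequence $(\mathcal X_n)$ is tight in $C([0,\infty);\mathbb R^2)$. Every subsequential limit $\mathfrak X$ has stationary increments. Almost surely it is locally Hölder continuous of every order less than $1/2$, and*
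$$\operatorname{area}(\mathfrak X[s,t])=(t-s)/4\qquad\text{for all }0\le s<t.$$
*For each $t$, along the same subsequence, $(\mathcal X_n,\mathcal L_n(t,\cdot))$ converges in law to $(\mathfrak X,4\cdot\mathbf 1_{\mathfrak X[0,t]})$, with the second coordinate in $L^1(\mathbb R^2)$.*

**Remark 2.3.** We do not prove that the subsequential limit is unique. The contour of the UST converges to $\mathrm{SLE}_8$ [LSW04], which makes $\mathrm{SLE}_8$ a natural candidate; we recall this suggestion being attributed to R. Kenyon. However, the walker does not follow that contour (see Section 3.2), and we make no claim about the identity of the limit.

### 2.1. Notation

- $|\cdot|$ is the supremum norm, $B(x,a)=\{v:|v-x|\le a\}$, and $B(a)=B(0,a)$.
- $c,C$ are positive absolute constants that may change from line to line.
- The diameter of a set of edges is that of the set of their endpoints.
- For a directed edge $e=(v,w)$, the edge out of $w$ that follows $(w,v)$ clockwise is $e^+$. The edges $e$ and $e^+$ have the same face on their left.
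- For a set $D$ of faces, $\mathcal E(D)$ is the set of directed edges whose left face is in $D$.
- For a vertex $z$, $\hat z$ is the directed edge from $z$ to $z+(1,0)$.

## 3. A joint Ray-Knight theorem

In Sections 3 and 4 the walk takes place on the finite graph $B(N)$, with $N$ sufficiently large in terms of all other parameters. The walker is in *state* $(e,T)$ if it is about to traverse $e$ and the rotors at all other vertices form the spanning tree $T$, directed towards the walker.

We root the dual tree of $T$ at the outer face. For a bounded face $f$, let $D_f(T)$ consist of $f$ and its descendants in the dual tree.

### 3.1. Cells

**Definition 3.1.** A *cell* consists of a simple cycle $\mathcal C$ directed clockwise, a vertex $y\in\mathcal C$ called the *marker*, and a forest $F$ that joins each vertex strictly inside $\mathcal C$ to $\mathcal C$ by a unique path, its *branch*. We denote the cell by the set $D$ of faces inside $\mathcal C$.

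The *root face* $f$ is the face of $D$ along the edge of $\mathcal C$ that leaves $y$. List its corners counterclockwise as $x_0=y,x_1,x_2,x_3$, and put $e_i=(x_i,x_{i+1})$, with indices modulo 4.

Let $S$ be the tree obtained from $F\cup\mathcal C$ by deleting the edge $\{x_3,x_0\}$. If $i\le2$ and $e_i\notin S$, then $e_i$ closes a cycle in $S$. This cycle has $f$ outside, so it is clockwise when directed along $e_i$. With marker $x_{i+1}$ and the restriction of $F$, it defines a cell $D^i$, called a *child* of $D$. If $e_i\in S$, put $D^i=\emptyset$.

By planar duality, the children partition $D\setminus\{f\}$. Their cycles and markers are determined by $\mathcal C$, $y$ and the branches of $x_1,x_2$.

The walker *enters* a cell when it is at $y$, the rotors on $\mathcal C$ follow $\mathcal C$, and the rotors inside follow the branches. The next lemma is a recursive form of the cycle reversal property.

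**Lemma 3.2.** *After entering $D$, the walker traverses each edge of $\mathcal E(D)$ exactly once, in the block order*
$$e_0,\ \mathcal E(D^0),\ e_1,\ \mathcal E(D^1),\ e_2,\ \mathcal E(D^2),\ e_3, \tag{3.1}$$
*entering each child on the way. It is then back at $y$, with $\mathcal C$ reversed and all other rotors unchanged. The states just before $e_0,\dots,e_3$ have the same tree.*

We call this portion of the walk the *sweep* of $D$.

*Proof.* We use induction on $|D|$. Consider a state $(e,T)$ with $e=(v,w)$.

If $e\in T$, the rotor at $w$ points to $v$, so one step leads to $(e^+,T)$.

If $e\notin T$, one step closes the fundamental cycle of $e$, with the walker at $w$. Suppose that this cycle is clockwise and that the lemma holds for it. After its sweep the rotor at $w$ points to $v$, and the other rotors form $T$ directed towards $w$. The state is again $(e^+,T)$.

Apply these observations to $e_0,e_1,e_2$ in turn. This leads to $(e_3,T)$, and traversing $e_3$ completes the reversal of $\mathcal C$. ∎

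Now fix an edge $e$ with the outer face on its left, and start from $(e,T)$. The same observations apply to every edge around the outer face. The walker therefore returns to $(e,T)$ after traversing every directed edge exactly once. We take $T$ uniform and call this periodic orbit the *tour*.

**Proposition 3.3** (Joint RKT).

1. *Every bounded face is the root face of exactly one cell swept by the tour. These cells are nested or disjoint. The sweep of $D$ lasts $4|D|$ steps and adds $\mathbf 1_{\mathcal E(D)}$ to the directed edge local times.*
2. *For a bounded face $f$, let $T_f$ be the common tree of the four states whose edge has $f$ on its left. Then $T_f$ is uniform. The cell with root face $f$ is $D_f(T_f)$. Its children are the sets $D_g(T_f)$, where $g$ ranges over the children of $f$ in the dual tree of $T_f$.*
3. *Fix a vertex $z$ away from the boundary, and let $D_0\supset D_1\supset\cdots$ be the cells with $\hat z\in\mathcal E(D_j)$. Let $\mathcal F_j$ be generated by the cycle and marker of $D_0$ and the branches of $x_1,x_2$ in $D_0,\dots,D_{j-1}$. Given $\mathcal F_j$, the forest of $D_j$ is uniform.*

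*Proof.* Part 1 and the description of the cells in part 2 follow from Lemma 3.2.

Tours started from different trees $T$ are different periodic orbits, so they have no state in common. Hence $T\mapsto T_f$ is injective, and therefore bijective.

A UST conditioned to contain given paths is uniform on the graph in which those paths are contracted. The paths revealed in $\mathcal F_j$ have no vertex strictly inside $D_j$. This gives part 3. ∎

By part 2, every nonnegative function $\Phi$ satisfies
$$E\sum_f\Phi(f,T_f)=E\sum_f\Phi(f,T). \tag{3.2}$$
This identity replaces the many trees seen by the walker with a single UST.

### 3.2. Comparison with the contour

Given a subgraph $H$, define the successor of $e=(v,w)$ to be $e^+$ if $e\in H$, and the next clockwise edge out of $v$ otherwise. If $H$ is a spanning tree, this orders all directed edges cyclically. This order is the *contour*, or Peano curve, of the tree.

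For a cell $D$, the choice $H=F\cup\mathcal C$ gives a cyclic order on $\mathcal E(D)$, the contour of the cell. We make it a linear order by starting at $e_0$. It then has the same block form (3.1) as the sweep.

For a child $D'$, the edges before and after $\mathcal E(D')$ in (3.1) are called the *early part* and the *late part* of the passage from $D$ to $D'$. We refer to them as the two *side parts*.

The cyclic order of $D'$ is obtained by closing up the interval $\mathcal E(D')$. Its linear order is not quite the inherited one. If $D'=D^i$, the inherited order ends with $(x_{i+1},x_i)$, whereas the order of $D'$ ends on arrival at its marker $x_{i+1}$ along the cycle. Thus a final block of edges is moved to the front. This block consists of the edges whose tail is the marker or has a branch ending at the marker.

Say that $z$ is *overtaken* in a cell if it is the marker or its branch ends at the marker. We have shown:

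**(O)** Edges of a child whose tails are not overtaken in the child have the same relative order in the child as in the parent.

## 4. The joint RKT excludes long excursions

The following is our counterpart of the excursion estimate in [KMMP26, Section 3].

**Proposition 4.1.** *Let $s,k\in\mathbb N$, $R=k^{13}s$, and let $\Lambda\subset\mathbb Z^2$ be a translate of $s\mathbb Z^2$. The probability that some segment of the tour stays in $B(R)$, has endpoints at distance at least $R$, and avoids $\Lambda$ is at most $Ce^{-ck}$.*

We need three lemmas. The first two are proved in Appendices A and B.

**Lemma 4.2.** *Fix a side, early or late, and integers $r\ge d\ge1$. Let $D_0$ be a cell with given cycle and marker and with a uniform forest. Let $z$ lie inside it, at distance at least $r$ from the cycle, and let $D_0\supset D_1\supset\cdots$ be the successive descendants containing $\hat z$. The probability that $z$ is overtaken in some $D_j$, while the first $j$ side parts on the chosen side all have diameter less than $d$, is at most $C(d/r)^{1/2}$.*

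An interval of a contour *covers* a box if it contains all directed edges with tails in that box.

**Lemma 4.3.** *Let $s,k\in\mathbb N$ and $R\ge ks$. Let $\mathcal B$ be the set of spanning trees having a contour interval in $B(4R)$ which has diameter at least $ks/2$ and covers no box of radius $2s$. Then $P(T\in\mathcal B)\le C(R/s)^2e^{-ck}$.*

Let $\Lambda$ be a translate of $s\mathbb Z^2$. A point of $\Lambda\cap B(4R)$ is *deep* in a cell if it lies inside, at distance greater than $s$ from the cycle. A cell is *$(\Lambda,k)$-good* if every cyclic interval of its contour that meets $B(3R)$ and has diameter at least $ks$ contains $\hat z$ for some deep point $z$.

**Lemma 4.4.** *If $R\ge ks$, then with probability at least $1-C(R/s)^4e^{-ck}$ all cells of the tour are $(\Lambda,k)$-good.*

*Proof.* Let $m=|\Lambda\cap B(4R)|$. Call $f$ *special* for a tree $T$ if one of the following holds:

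- some point deep in $D_f(T)$ is deep in none of its children;
- two of its children contain deep points.

Any tree has at most $m$ faces of the first kind and $m-1$ of the second.

Suppose that $D'$ is a maximal cell that is not good. Assume first that it has a parent $D$, with root face $f$. Then $D$ is good, which has two consequences.

First, $\mathcal E(D')$ contains $\hat z$ for some $z$ deep in $D$. Otherwise $\mathcal E(D')$ itself would be an interval violating goodness in $D$.

Second, some point deep in $D$ is not deep in $D'$. Otherwise a violating interval of $D'$, with $\mathcal E(D)\setminus\mathcal E(D')$ inserted if necessary, would violate goodness in $D$.

Together these facts show that $f$ is special for $T_f$.

Next, shorten a violating interval of $D'$ so that it has diameter $ks$ and lies in $B(4R)$. It is a union of at most two contour intervals of $T_f$, one of which has diameter at least $ks/2$. That interval covers no box of radius $2s$, since such a box would contain a point deep in $D'$. Hence $T_f\in\mathcal B$. If $D'$ has no parent, the same argument gives $T\in\mathcal B$.

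By (3.2), the probability that some cell is not good is at most
$$P(T\in\mathcal B)+E\sum_f\mathbf 1\{f\text{ is special for }T,\ T\in\mathcal B\}\le(1+2m)P(T\in\mathcal B).$$
Lemma 4.3 completes the proof. ∎

*Proof of Proposition 4.1.* We may assume that $k$ is large. Put $r=k^{11}s$ and choose a translate $\Lambda'\subset\Lambda$ of $r\mathbb Z^2$. Set
$$\mathcal Z=\Lambda\cap B(4R),\qquad \mathcal Z'=\Lambda'\cap B(4R),$$
so that $|\mathcal Z|\le Ck^{26}$ and $|\mathcal Z'|\le Ck^4$. Let $\mathcal G$ be the event that all cells are both $(\Lambda,k)$-good and $(\Lambda',k)$-good. By Lemma 4.4, $P(\mathcal G^c)\le Ce^{-ck}$. From now on, "deep" refers to $\Lambda'$.

**Step 1: reduction to a chain of cells.** Suppose that $\mathcal G$ occurs and that a segment as in the statement exists. Identify cells with their root faces. By (3.1), the left faces of consecutive steps of the tour are equal or are related as parent and child. The segment therefore contains a step whose left face $f$ is the last common ancestor of its first and last left faces. One of those two faces is at distance at least $R/2-3$ from $f$.

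Consider the chain of cells from a child of $f$ down to that face. If it is the last face, the segment enters all these cells and traverses the early parts between them. If it is the first face, the segment leaves all these cells and traverses the late parts. In both cases the markers lie in $B(R)$, consecutive markers are at distance one, and the extreme markers are at distance at least $R/3$.

Stop the chain when the marker first reaches distance $R/6$ from its initial position. The last retained cell has diameter at least $R/6-1\ge kr$, so it has a deep point $z^*\in\mathcal Z'$.

Now fix $z^*\in\mathcal Z'$ and a side. Let $D_j$ and $\mathcal F_j$ be as in Proposition 3.3(3) for $z^*$, and let $y_j$ be the marker of $D_j$. Call the passage from $D_j$ to $D_{j+1}$ *quiet* if $z^*$ is deep in $D_{j+1}$ and the chosen side part contains no $\hat z$ with $z\in\mathcal Z$. It suffices to bound the probability of the event
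$$H=\{\text{a run of quiet passages starts in }B(R)\text{ and moves the marker by at least }R/6\}.$$

**Step 2: one trial.** Let $\sigma$ be a stopping time with $y_\sigma\in B(2R)$, and let $\sigma'$ be the first later index with $|y_{\sigma'}-y_\sigma|=3kr$. Let $A$ be the event that $\sigma'$ exists and all passages between $\sigma$ and $\sigma'$ are quiet. We claim that
$$P(A\mid\mathcal F_\sigma)\le\tfrac14+P(\mathcal G^c\mid\mathcal F_\sigma). \tag{4.1}$$

Let $W$ be the set of points deep in $D_\sigma$. Suppose that $A\cap\mathcal G$ occurs, so that $z^*\in W$. Suppose also that no $z\in W$ is overtaken in a cell $D_j$ containing $\hat z$ with $\sigma<j\le\sigma'$.

If the chosen side is the early one, let $z\in W$ be the point for which $\hat z$ comes first in the order of $D_\sigma$. By (O), it stays first among the remaining edges $\hat w$, $w\in W$. It cannot be removed with an early part, because the passages are quiet. It cannot be removed with a late part, because $\hat z^*$ remains. Thus $\hat z\in\mathcal E(D_j)$ for all $\sigma\le j\le\sigma'$.

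Every point deep in $D_j$ belongs to $W$, so the interval preceding $\hat z$ contains no edge $\hat w$ with $w$ deep. Since $D_j$ is $(\Lambda',k)$-good, $|y_j-z|\le kr$. Hence $|y_{\sigma'}-y_\sigma|\le2kr$, a contradiction. For the late side, use the last point of $W$ and the interval following it.

So on $A\cap\mathcal G$ some point of $W$ is overtaken. Moreover, all the side parts in question have diameter less than $ks$, because the cells are $(\Lambda,k)$-good and the passages are quiet. Proposition 3.3(3) and Lemma 4.2 give
$$P(A\cap\mathcal G\mid\mathcal F_\sigma)\le C|\mathcal Z'|(ks/r)^{1/2}\le C/k\le\tfrac14 .$$
This proves (4.1).

**Step 3: repeated trials.** Let $\alpha_1$ be the first index with marker in $B(R)$. Let $\alpha_{h+1}$ be the first such index after the first non-quiet passage following $\alpha_h$. While $z^*$ remains deep, each non-quiet passage removes some $\hat z$ with $z\in\mathcal Z$. Hence on $H$ there is $h\le|\mathcal Z|+1$ such that quiet passages starting at $\alpha_h$ move the marker by at least $R/12$.

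This requires $\lfloor k/36\rfloor$ consecutive occurrences of the event in Step 2. Put $M_j=P(\mathcal G^c\mid\mathcal F_j)$. By (4.1), each trial that starts with $M_j\le1/4$ has conditional probability at most $1/2$. Doob's inequality gives $P(\sup_jM_j>1/4)\le4P(\mathcal G^c)$. Therefore
$$P(H)\le4P(\mathcal G^c)+(|\mathcal Z|+1)2^{-\lfloor k/36\rfloor}\le Ce^{-ck}.$$
Summing over $z^*$ and the two sides, and adding $P(\mathcal G^c)$, completes the proof. ∎

## 5. Proofs of Theorems 2.1 and 2.2

Start the tour of $B(N)$ at a uniformly chosen edge out of $0$. The tree at that moment is uniform, by Proposition 3.3(2). As $N\to\infty$ it converges locally to the UST of $\mathbb Z^2$, which is connected [BLPS01]. The directions towards $0$ therefore converge too, and any finite portion of the tour converges in law to that of $X$. In particular, $X$ uses each directed edge at most once.

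The uniform law on all states $(e,T)$ is invariant. Under it, $e$ is far from the boundary with probability tending to one. Letting $N\to\infty$ shows that $X$ has stationary increments, in agreement with [CGLL21].

*Proof of Theorem 2.1.* Let $s=\lceil2\sqrt n\rceil$. The set $\{X_0,\dots,X_n\}$ has at most $s^2/2$ points, so it avoids at least half of the $s^2$ translates of $s\mathbb Z^2$. Averaging Proposition 4.1 over these translates and letting $N\to\infty$, we obtain
$$P\Big(\max_{j\le n}|X_j|\ge k^{13}s\Big)\le 2Ce^{-ck}.$$
This proves (2.1) and the upper moment bounds.

For the lower bounds, note that the walker visits at least $mn/4$ vertices in $mn$ steps. Hence
$$c\sqrt{mn}\le\max_{j\le mn}|X_j|\le\sum_{i<m}|X_{(i+1)n}-X_{in}|+\max_{i<m}\max_{j\le n}|X_{in+j}-X_{in}|.$$
By stationarity and the fourth moment bound from (2.1), the right side has expectation at most $mE|X_n|+Cm^{1/4}\sqrt n$. Taking $m$ to be a large constant gives $E|X_n|\ge c\sqrt n$. The other lower bounds follow from Hölder's inequality and the upper bounds. ∎

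*Proof of Theorem 2.2.* Tightness and Hölder continuity follow from Theorem 2.1, stationarity and Kolmogorov's criterion. Stationarity of increments passes to the limit.

For the local times we use the following consequence of [BM11, Theorem 1.1]. For each $\varepsilon>0$ there is $K$ such that, for all $a\ge1$, with probability at least $1-\varepsilon$ all paths of the UST of $\mathbb Z^2$ between vertices of $B(a)$ stay in $B(Ka)$. The same holds for the dual tree, which is also a UST.

Fix a vertex $z$, and let $f(T)$ be the last common ancestor in the dual tree of the faces meeting $B(z,a)$. Apply the preceding fact first to the dual tree, and then to the tree path that bounds $D_{f(T)}(T)$. After increasing $K$, we get for large $N$
$$P\big(D_{f(T)}(T)\subset B(z,Ka)\big)\ge1-\varepsilon.$$
By (3.2), the same bound holds for the smallest cell of the tour containing those faces. Such a cell is swept in at most $CK^2a^2$ steps.

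Let $N\to\infty$. If $|z|>Ka$, we conclude that with probability at least $1-\varepsilon$, every visit of $X$ to $B(z,a)$ lies within $CK^2a^2$ steps of four departures from $z$.

By the Skorokhod representation we may assume that $\mathcal X_n\to\mathfrak X$ almost surely. Fix $t>0$ and $x\ne0$. If $x\notin\mathfrak X[0,t]$, then $\mathcal L_n(t,x)=0$ for large $n$.

For $t'<t$, apply the previous conclusion with $z=\lfloor x\sqrt n\rfloor$ and $a=\eta\sqrt n$, where $K\eta<|x|$ and $CK^2\eta^2<t-t'$. It gives
$$\limsup_n P\big(x\in\mathfrak X[0,t'],\ \mathcal L_n(t,x)\ne4\big)\le\varepsilon .$$
Since $\varepsilon$ and $t'$ are arbitrary, $\mathcal L_n(t,x)\to4\cdot\mathbf 1_{\mathfrak X[0,t]}(x)$ in probability for almost every $x$.

These functions are bounded by 4 and their supports are tight, so they converge in $L^1$ in probability. Since $\int\mathcal L_n(t,x)\,dx=\lfloor nt\rfloor/n$, the area of $\mathfrak X[0,t]$ is $t/4$. Stationarity gives the area formula for rational $s<t$, and monotonicity gives it for all $s<t$. ∎

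## Appendix A. Results about harmonic measure in a cell

For a simple cycle $\mathcal C$, let $G$ and $\omega$ be the Green function and the exit distribution of simple random walk inside $\mathcal C$. We set $G=0$ if either argument is not strictly inside, and we write $\delta(z)=\operatorname{dist}(z,\mathcal C)$. By Wilson's algorithm [Wi96], a branch of a uniform forest is the loop erasure of this walk.

We use three known estimates, all uniform in $\mathcal C$.

**(R1)** (Beurling estimates; see [LL10].) Let $y\in\mathcal C$ and $1\le a<b$. A walk started in $B(y,a)$ reaches distance $b$ from $y$ by its exit time with probability at most $C(a/b)^{1/2}$. A walk started at distance $b$ reaches $B(y,a)$ by its exit time with probability at most $C(a/b)^c$.

**(R2)** (See [LL10, KL05].) For $z$ strictly inside, $G(z,z)=\frac2\pi\log\delta(z)+O(1)$. Also $G(v,z)\le C$ if $|v-z|\ge\delta(z)/4$.

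**(R3)** ([Ch16, Proposition 3.1].) Let $\Omega$ be a connected component of the vertices strictly inside $\mathcal C$, with its outgoing edges in cyclic order. Let $e,e'$ be outgoing edges, let $v$ be the tail of $e$, and let $u\in\Omega$. If both closed arcs between $e$ and $e'$ have $\omega(u,\cdot)$-measure at least $1/32$, then $\omega(v,e')\asymp\omega(u,e)\,\omega(u,e')$.

For a cell containing $z$, put $g=G(x_1,z)+G(x_2,z)$. We show that large side parts occur at a rate much higher than $g$, whereas overtaking occurs at a rate at most of order $g$.

**Lemma A.1.** *Suppose that $\delta(z)\ge\rho$ and that $\rho/d$ is larger than a suitable constant. For either side, the side part of the passage to the child containing $\hat z$ has diameter at least $d$ with probability at least $c(\rho/d)^{1/2}g$.*

*Proof.* Assume $g>0$, and choose $v\in\{x_1,x_2\}$ with $G(v,z)\ge g/2$. Let $e=(x_1,x_0)$ if $v=x_1$, and $e=(x_2,x_3)$ otherwise.

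From $z$, draw a horizontal and a vertical ray, both directed away from $y$, until they hit $\mathcal C$. Their union $\Gamma$ is at distance at least $\rho$ from $y$. Together with the arc of $\mathcal C$ through $y$, it forms a simple cycle $\mathcal C'$ around $v$. Let $\omega'$ be its exit distribution. Deleting the edge $\{x_0,x_3\}$ splits $\mathcal C'\setminus\Gamma$ into two paths, $A^-\ni x_0$ and $A^+\ni x_3$.

A walk that reaches $B(z,\delta(z)/2)$ then hits $\Gamma$ before $\mathcal C$ with probability at least $c$. Hence (R2) gives
$$G(v,z)\le C\omega'(v,\Gamma). \tag{A.1}$$

Let $L$ be a large integer constant. The boundary of $B(y,Ld)$ separates the root face from $\Gamma$, so one of its arcs inside $\mathcal C'$ does so. This arc joins $A^-$ to $A^+$. Since $G(v,z)>0$, it has inner vertices, and they lie in the component of $v$ inside $\mathcal C'$. At these vertices, (R1) gives
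$$\omega'(\cdot,\Gamma)\le C(Ld/\rho)^{1/2}\le\tfrac14,\qquad \omega'(\cdot,B(y,d))\le\tfrac1{32}.$$

Starting from $A^-$, let $u$ be the first inner vertex of the arc with $\omega'(u,A^+)\ge1/4$. It exists because the last inner vertex is adjacent to $A^+$. Its predecessor gives mass at least $1/2$ to $A^-$, so $\omega'(u,A^-)\ge1/8$.

In the cyclic order of outgoing edges, $e$ lies at the junction of $A^-$ and $A^+$. Thus (R3) applies to $e$ and any edge ending on $\Gamma$. Summing over these edges gives
$$\omega'(v,\Gamma)\le C(d/\rho)^{1/2}\,\omega'(u,e). \tag{A.2}$$

Among the edges ending on $A^-$, discard those ending in $B(y,d)$. Discard also those whose closed arc back to $e$ along $A^-$ has mass less than $1/32$. The remaining edges have $\omega'(u,\cdot)$-mass at least $1/16$, and (R3) applies to each of them. With (A.1) and (A.2), this yields
$$\omega'\big(v,A^-\setminus B(y,d)\big)\ge c\,\omega'(u,e)\ge c(\rho/d)^{1/2}g.$$

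With at least this probability, the branch of $v$ avoids $\Gamma$ and ends at some $w\in A^-\setminus B(y,d)$. The branch and the root face then separate $z$ from the counterclockwise arc of $\mathcal C$ from $y$ to $w$. No child crosses the branch, so this arc belongs to the early part, which therefore has diameter at least $d$. For the late part, exchange $A^-$ and $A^+$. ∎

*Proof of Lemma 4.2.* We may assume that $r/d$ is large. A subscript $j$ will refer to the cell $D_j$. By (R2), we can choose a constant $K$ such that $\delta_j(z)<\rho:=r/K$ implies $G_0(z,z)-G_j(z,z)\ge1$. Let $\kappa$ be the first $j$ with $\delta_j(z)<\rho$, and redefine $g_j=0$ for $j\ge\kappa$.

Call the passage from $D_j$ to $D_{j+1}$, $j<\kappa$, *large* if its chosen side part has diameter at least $d$. Let $\tau$ be the index of the first large passage, with $\tau=\infty$ if there is none. The event $\{j\le\tau+2\}$ belongs to $\mathcal F_j$, and at most three large passages have index $j\le\tau+2$. Lemma A.1 therefore gives
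$$E\sum_{j\le\tau+2}g_j\le C(d/r)^{1/2}. \tag{A.3}$$

We claim that on $\{j<\kappa\}$,
$$E\big[G_j(z,z)-G_{j+1}(z,z)\mid\mathcal F_j\big]\le g_j, \tag{A.4}$$
$$P(z\text{ is overtaken in }D_j\mid\mathcal F_j)\le C\,E[g_j+g_{j+1}+g_{j+2}\mid\mathcal F_j]. \tag{A.5}$$

Sum these inequalities over $j\le\tau$, $j<\kappa$, and use (A.3). The first gives $P(\tau=\infty)\le C(d/r)^{1/2}$. The second gives the same bound for the probability that $z$ is overtaken in some $D_j$ with $j\le\tau$ and $j<\kappa$. Together these prove the lemma. It remains to prove the claims.

**Proof of (A.4).** Let $\beta$ be the union of the branches of $x_1$ and $x_2$, and let $G^\beta$ be the Green function with additional killing on $\beta$. The vertices of the next cycle lie in $\mathcal C_j\cup\beta$, so $G_{j+1}(z,z)\ge G^\beta(z,z)$.

By the matrix-tree theorem, $G_j(z,z)/4$ is the number of forests rooted at $\mathcal C_j\cup\{z\}$ divided by the number rooted at $\mathcal C_j$. Apply the same formula to $G^\beta$ and sum over $\beta$. This gives
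$$E[G^\beta(z,z)\mid\mathcal F_j]=q\,G_j(z,z),$$
where $q$ is the probability that neither $x_1$ nor $x_2$ is joined to $z$ in a uniform forest rooted at $\mathcal C_j\cup\{z\}$. Wilson's algorithm gives $1-q\le g_j/G_j(z,z)$, and (A.4) follows.

**Proof of (A.5).** Choose coordinates with $y=(0,0)$ and $x_3=(0,1)$. The root face is then $[0,1]^2$, and $x_1=(1,0)$. Put $v=(0,-1)$ and $w=(1,-1)$. The vertex $(-1,0)$ is not strictly inside the cycle, so the left side of (A.5) equals
$$\tfrac14\big(G_j(x_1,z)+G_j(v,z)\big).$$
The first term is bounded by $g_j$. For the second, assume that $G_j(v,z)>0$. Then $v$ lies in the component $\Omega$ of $z$, and there are three cases.

- *Both $x_1$ and $w$ are strictly inside.* Then $G_j(v,z)\le16\,G_j(x_1,z)\le16g_j$.

- *The vertex $x_1$ is strictly inside and $w\in\mathcal C_j$.* The diagonal from $y$ to $w$ separates $x_1$ from $\Omega$. With probability at least $1/4$, the branch of $x_1$ is the single edge to $w$. In that case $D_{j+1}$ has root face $[0,1]\times[-1,0]$ and $\Omega$ is unchanged, so $g_{j+1}\ge G_j(v,z)$.

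- *The vertex $x_1$ lies on $\mathcal C_j$.* Then $(y,x_1)$ is a chord, $D_{j+1}$ has marker $x_1$, and $\Omega$ is unchanged. The successor of $x_1$ on the cycle is not $(1,1)$, since $[0,1]^2$ is inside $\mathcal C_j$. So it is $w$ or $(2,0)$.

  If the successor is $w$, then $g_{j+1}\ge G_j(v,z)$. If it is $(2,0)$ and $w$ is strictly inside, then $g_{j+1}\ge G_j(w,z)\ge G_j(v,z)/4$.

  Otherwise $(x_1,w)$ is a chord, and $D_{j+2}$ has marker $w$. The same orientation argument forces the successor of $w$ to be $(1,-2)$. Then $v$ is a corner of the root face, and $g_{j+2}\ge G_j(v,z)$.

In each case $\delta(z)$ is unchanged during the passages used, so the indices stay below $\kappa$. This proves (A.5). ∎

## Appendix B. A technical result on the UST contour

We prove Lemma 4.3 by coarse graining. Call $x\in\ell\mathbb Z^2$ *bad* if some contour interval in $B(x,3\ell)$ has diameter at least $\ell$ and covers no box of radius $\eta\ell$. This event depends only on the edges in $B(x,3\ell)$.

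We first show that for every large integer $K$ there are $\eta>0$ and $\ell_0$ such that
$$P\big(x\text{ is bad}\mid\text{edges outside }B(x,K\ell)\big)\le C_0K^{-2},\qquad \ell\ge\ell_0, \tag{B.1}$$
where $C_0$ does not depend on $K$.

A UST of $B(x,K\ell)$ with any identification of boundary vertices lies stochastically between the wired and the free UST [BLPS01]. Fix an edge $e$ in $B(x,3\ell)$, and let $h$ be the difference of the free and wired potentials for a unit current between its endpoints. By Kirchhoff's formula, the two inclusion probabilities of $e$ differ by $\Delta=|\nabla_eh|$. The Dirichlet energy of $h$ also equals $\Delta$.

Since $h$ is harmonic inside the box, the mean value inequality gives $\Delta^2\le C\Delta/(K\ell)^2$. Summing over $e$ in a monotone coupling, we see that boundary conditions change the law in $B(x,3\ell)$ by at most $CK^{-2}$ in total variation.

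It therefore suffices to consider a disc of radius $10K\ell$ around $x$ with one wired and one free boundary arc. There the rescaled contour converges in law to chordal $\mathrm{SLE}_8$, uniformly up to reparametrization [LSW04, Theorem 1.3].

Every nontrivial segment of $\mathrm{SLE}_8$ contains a disc that the rest of the curve avoids. Indeed, the curve is space-filling, so by Baire's theorem and scaling each of its hulls has interior points. By the Markov property the same holds for hull increments, and the curve never re-enters the interior of a hull.

By uniform continuity of the limit curve, finitely many such discs serve for all segments of rescaled diameter at least one. The discrete contour visits every directed edge. Thus uniform convergence shows that $P(x\text{ is bad})\le K^{-2}$ for small $\eta$ and large $\ell$. This proves (B.1).

Now fix $K\ge48C_0$ and take $\ell=C_1s$, where the integer $C_1$ is at least $\ell_0$ and $2/\eta$. We may assume that $k$ is large.

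Suppose that $T\in\mathcal B$. All points of $\ell\mathbb Z^2$ within distance $\ell$ of the offending interval are bad. They contain a nearest-neighbor path in $\ell\mathbb Z^2$ whose endpoints are at distance at least $ks/2-2\ell$.

Let $p_0$ be the first point of this path. As long as the final point is at distance at least $3K\ell$ from $p_i$, let $p_{i+1}$ be the last point of the path at distance $3K\ell$ from $p_i$. This produces bad points $p_0,\dots,p_m$, with $m=\lfloor ck\rfloor$, whose boxes $B(p_i,K\ell)$ are disjoint.

There are at most $C(R/s)^2(24K)^m$ such sequences. By (B.1),
$$P(T\in\mathcal B)\le C(R/s)^2\,(24C_0/K)^m\le C(R/s)^2\,2^{-m}.$$
This proves Lemma 4.3. ∎

## References

[BLPS01] I. Benjamini, R. Lyons, Y. Peres, O. Schramm. Uniform spanning forests. *Ann. Probab.* 29 (2001).

[BM11] M. T. Barlow, R. Masson. Spectral dimension and random walks on the two dimensional uniform spanning tree. *Comm. Math. Phys.* 305 (2011).

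[CCG15] M. Chan, T. Church, J. A. Grochow. Rotor-routing and spanning trees on planar graphs. *Int. Math. Res. Not.* (2015).

[CGLL21] S. H. Chan, L. Greco, L. Levine, P. Li. Random walks with local memory. *J. Stat. Phys.* 184 (2021).

[Ch16] D. Chelkak. Robust discrete complex analysis: a toolbox. *Ann. Probab.* 44 (2016).

[FLP16] L. Florescu, L. Levine, Y. Peres. The range of a rotor walk. *Amer. Math. Monthly* 123 (2016).

[HLMPPW08] A. E. Holroyd, L. Levine, K. Mészáros, Y. Peres, J. Propp, D. B. Wilson. Chip-firing and rotor-routing on directed graphs. *In and Out of Equilibrium 2*, Birkhäuser, 2008.

[KL05] M. J. Kozdron, G. F. Lawler. Estimates of random walk exit probabilities and application to loop-erased random walk. *Electron. J. Probab.* 10 (2005).

[KMMP26] E. Kosygina, L. Marêché, T. Mountford, J. Peterson. Functional limit theorems for self-interacting random walks. arXiv:2610.28935.

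[KP25] E. Kosygina, J. Peterson. Convergence of rescaled "true" self-avoiding walks to the Tóth-Werner "true" self-repelling motion. arXiv:2502.10960.

[LL10] G. F. Lawler, V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[LSW04] G. F. Lawler, O. Schramm, W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. *Ann. Probab.* 32 (2004).

[PDDK96] V. B. Priezzhev, D. Dhar, A. Dhar, S. Krishnamurthy. Eulerian walkers as a model of self-organized criticality. *Phys. Rev. Lett.* 77 (1996).

[PPS98] A. M. Povolotsky, V. B. Priezzhev, R. R. Shcherbakov. Dynamics of Eulerian walkers. *Phys. Rev. E* 58 (1998).

[Wi96] D. B. Wilson. Generating random spanning trees more quickly than the cover time. *Proc. 28th ACM STOC*, 1996.
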